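\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\h}{\mathfrak h}
\newcommand{\J}{\mathcal J}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bx}{\mathbin{\square}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Classical multivariate orthogonality and Toda]{Classical multivariate orthogonal polynomials,\\ Jordan algebras and separable Toda flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Multivariate orthogonal polynomials, Meixner class, quadratic variance functions, Krall--Sheffer problem, Toda equations, quasi-tau matrices, Jordan algebras}
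\subjclass{33C50, 42C05, 37K10, 17C20, 62H05}

\begin{abstract}
The problems of Meixner and Bochner, which single out the classical orthogonal polynomials on the line, are solved for measures in any number $D$ of real variables. The polynomials with an exponential generating function are shown to be those whose quasi-tau matrices solve the multivariate Toda lattice by separation of variables. Their measures are exactly the products of simple quadratic laws and Wishart laws on symmetric cones. This classifies all natural exponential families with a quadratic variance function, a problem posed by Letac. Bochner's problem is taken in the form of Krall and Sheffer: the polynomials must be eigenfunctions of a second order differential operator, with an eigenvalue that depends only on the total degree. The solutions are exactly the products of Gaussian and Wishart laws, and the Dirichlet laws on trace one sections of symmetric cones. No density is assumed, and the support may be an algebraic variety. For quasi-definite functionals the solutions are described by Jordan algebras with a nondegenerate associative form.
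\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the classical families of multivariate orthogonal polynomials, in the senses of Meixner and of Krall and Sheffer, and finds all separable solutions of the Toda lattice attached to a measure. We first recall the two classification problems and the Toda equations. We then describe the results and the layout.

\subsection{On the Bochner problem}
By Bochner's theorem \cite{Bo}, the Hermite, Laguerre and Jacobi polynomials are the only orthogonal polynomials of a positive measure on the line that are eigenfunctions of a second order differential operator. Krall and Sheffer \cite{KS} asked the same question in two variables, with an eigenvalue that depends only on the total degree. They found nine types. Five of them have a positive weight: three products of Hermite and Laguerre weights, the disk and the triangle. The connection of this list with superintegrable systems was found in \cite{HVYZ}.

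In more variables the standard examples are the products, the ball and the simplex \cite{DX}. Xu \cite{Xu} found further families on circular cones. We know of no classification for $D\geq3$. Iliev and Xu \cite{IX} solved an analogous problem for a class of difference operators. Bakry, Orevkov and Zani \cite{BOZ} studied the wider problem in which the eigenvalue may vary within a degree, and solved it for bounded plane domains.

\subsection{On the Meixner problem}
Meixner \cite{Me} found all orthogonal polynomials with a generating function of the form $e^{x\psi(z)+\omega(z)}$. Their measures are the normal, Poisson, gamma, binomial, negative binomial and hyperbolic laws. Morris \cite{Mo} showed that the same laws generate the exponential families whose variance is a quadratic function of the mean. The two properties remain equivalent in several variables \cite{Fe,Po}.

Letac \cite{Le} posed the problem of classifying the quadratic variance functions on $\R^D$ and solved the affine case. Casalis settled two further cases. Homogeneous quadratic variance functions belong to Wishart laws on symmetric cones \cite{Ca1}. The \emph{simple} ones, whose quadratic part is a multiple of $mm^\top$, fall into $2D+4$ types \cite{Ca2}. To our knowledge the general case has remained open.

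\subsection{On the Toda equations}
Ariznabarreta and Ma\~nas \cite{AM} constructed the integrable hierarchy of multivariate orthogonal polynomials. Along the flows $\mu\mapsto e^{\ip tx}\mu$, the Gram matrices $H_{[k]}$ of the monic polynomials, which they call quasi-tau matrices, satisfy
\begin{equation}\label{toda}
\frac{\partial}{\partial t_b}\Big(\frac{\partial H_{[k]}}{\partial t_a}H_{[k]}^{-1}\Big)
=\Lambda_{a,k}H_{[k+1]}\Lambda_{b,k}^\top H_{[k]}^{-1}-H_{[k]}\Lambda_{b,k-1}^\top H_{[k-1]}^{-1}\Lambda_{a,k-1}.
\end{equation}
Here the constant matrix $\Lambda_{a,k}$ represents multiplication of the monomials of degree $k$ by $x_a$. For $D=1$ the solutions with separated variables come from Meixner's polynomials; see \cite{NZ}.

\subsection{Aims, results and structure of the paper}
Our aim is a complete answer to both classification problems, for every $D$.

\subsubsection{Results}
\begin{enumerate}
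\item A measure is in the Meixner class if and only if it is, up to an affine map, a product of simple quadratic laws and Wishart laws (Theorem \ref{thm:meixner}). So the two classes of Casalis generate all quadratic exponential families.
\item These are exactly the measures whose solution of \eqref{toda} is separable. Their quasi-tau matrices and tau functions are given in closed form (Theorem \ref{thm:toda}).
\item A measure solves the Krall--Sheffer problem if and only if it is, up to an affine map, a product of a Gaussian and a Wishart law, or the Dirichlet law of a Euclidean Jordan algebra of dimension $D+1$ (Theorem \ref{thm:bochner}). Theorem \ref{thm:formal} covers quasi-definite functionals.
\end{enumerate}
The laws in these lists are known. What is new is that there are no others. The wider problem of \cite{BOZ} is not solved here.

For (1), we show that the linear part of the variance function lies in the first prolongation of the Lie algebra that preserves its quadratic part. Cartan's classification of such Lie algebras then leaves two possibilities. A related rigidity is behind the uniqueness theorem of Fu and Hwang \cite{FH}. For (3), the Pearson equation forces the Jordan identity. Jordan algebras were obtained from other probabilistic identities in \cite{Ca1,LW}. The reduction of the Jacobi case to the Laguerre case uses the classical relation between Wishart and Dirichlet laws, see \cite{OR}.

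\subsubsection{The layout of the paper}
In \S\ref{s:setting} we fix the notation. In \S\ref{s:toda} we relate generating functions, variance functions and Toda flows. The Meixner class is classified in \S\ref{s:meixner} and the Bochner class in \S\ref{s:bochner}. Appendices \ref{a:jordan} and \ref{a:cited} state the published theorems that we use, and Appendix \ref{a:proofs} contains three deferred proofs.

\section{Multivariate orthogonality and cumulants}\label{s:setting}

\subsection{Orthogonal polynomials and quasi-tau matrices}
Throughout, $\mu$ is a probability measure on $E=\R^D$ with finite moments of all orders, not concentrated on an affine hyperplane. It is \emph{standardized} if it has mean $0$ and covariance $I$. The classes studied below are invariant under affine maps, so we may standardize when convenient.

Let $\Pi_k$ be the space of polynomials of degree at most $k$. An \emph{orthogonal polynomial of degree $k$} is an element of $\Pi_k$ orthogonal to $\Pi_{k-1}$ in $L^2(\mu)$. Eigenvalue equations for these polynomials are understood $\mu$-almost everywhere.

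As in \cite{AM}, $\chi_{[k]}$ is the vector of monomials of degree $k$, $P_{[k]}=\chi_{[k]}+\cdots$ is the corresponding vector of orthogonal polynomials, and $H_{[k]}=\int P_{[k]}P_{[k]}^\top\dd\mu$. We do not assume that $H_{[k]}$ is invertible. For $a\in E$ let $P_k[a]$ be an orthogonal polynomial with leading term $\ip ax^k$. Then
\begin{equation}\label{hk}
h_k(a,b):=\int P_k[a]P_k[b]\dd\mu=\chi_{[k]}(a)^\top\mathcal M_{[k]}H_{[k]}\mathcal M_{[k]}\chi_{[k]}(b),
\end{equation}
where $\mathcal M_{[k]}$ is the diagonal matrix of multinomial coefficients.

\subsection{The variance function}
Let $\mu$ be centered. We consider the formal power series
\[
K(\theta)=\log\int e^{\ip\theta x}\dd\mu,\qquad m(\theta)=\nabla K(\theta).
\]
The covariance is invertible, so $m$ has a formal inverse $\theta(z)$.

\begin{definition}
The \emph{variance function} $V$ is defined by $\nabla^2K(\theta)=V(m(\theta))$. We also put
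\[
G(z,x)=e^{\ip{\theta(z)}x-K(\theta(z))},\qquad \Phi(z,w)=\int G(z,x)G(w,x)\dd\mu(x),
\]
and, for $u\in E$,
\[
X_u=\ip uz+\partial_{V(z)u},
\]
where $\partial_\xi$ is the derivative along $\xi$. A superscript $z$ or $w$ shows the variable on which an operator acts.
\end{definition}

\begin{pro}\label{basic}
\begin{enumerate}
\item $\int G\dd\mu=1$, $\int xG\dd\mu=z$ and $\int xx^\top G\dd\mu=V(z)+zz^\top$.
\item $X_u^z\Phi=X_u^w\Phi$.
\item $\partial_{V(z)u}\ip{V(z)v}{w}$ is symmetric in $u,v,w$.
\item If $V$ is a polynomial, then $\mu$ has exponential moments near $\theta=0$ and is determined by $V$.
\end{enumerate}
\end{pro}
\begin{proof}
Item (1) follows by differentiating $e^K$. The operator $\partial_{V(z)u}$ is the derivative along $u$ in the variable $\theta$. Hence $X_uG=\ip uxG$, which gives (2), and the expression in (3) is $K'''(u,v,w)$.

If $V$ is a polynomial, then $s\mapsto m(s\theta)$ solves the analytic equation $\dot m=V(m)\theta$ with $m(0)=0$. So $m$ and $K$ converge near $0$ and are determined by $V$. By monotone convergence $\int\cosh\ip\theta x\dd\mu<\infty$ for small $\theta$, and (4) follows.
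\end{proof}

\subsection{Wishart and Dirichlet laws}
Let $\J=\bigoplus\J_i$ be a Euclidean Jordan algebra, with simple ideals $\J_i$ of rank $r_i$, Peirce constant $a_i$ and unit $e_i$; see Appendix \ref{a:jordan}. Choose numbers
\begin{equation}\label{wallach}
p_i\in\Big\{\frac{a_i}2,\frac{2a_i}2,\dots,\frac{(r_i-1)a_i}2\Big\}\cup\Big(\frac{(r_i-1)a_i}2,\infty\Big).
\end{equation}
For $r_i=1$ this means $p_i>0$.

\begin{definition}
The \emph{Wishart law} is the law of the random element $W\in\J$ with
\[
\Ex\, e^{\tr(\theta W)}=\prod_i\det(e_i-\theta_i)^{-p_i}.
\]
The \emph{Dirichlet law} is the law of $W/\tr W$ on the hyperplane $\tr w=1$.
\end{definition}

If every $p_i$ lies in the half-line in \eqref{wallach}, the Dirichlet law has density proportional to $\prod_i\det(w_i)^{p_i-\dim\J_i/r_i}$. Otherwise it is carried by a proper algebraic variety.

\section{On the Meixner class and Toda}\label{s:toda}

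\subsection{Generating functions}
\begin{definition}
The measure $\mu$ is in the \emph{Meixner class} if there are formal series $\psi(z)$ and $\omega(z)$, vanishing at $0$ and with $\psi'(0)$ invertible, such that for every $k$ the part of degree $k$ in $z$ of $e^{\ip{\psi(z)}x+\omega(z)}$ is orthogonal to $\Pi_{k-1}$.
\end{definition}

When $V$ has degree at most two we write
\[
V(z)=V(0)+A_z+B(z),\qquad X_u=\partial_{V(0)u}+X_u^0+X_u^+,
\]
with $A$ linear, $B$ quadratic, and
\[
X_u^0=\partial_{A_zu},\qquad X_u^+=\ip uz+\partial_{B(z)u}.
\]
The equivalence in the next proposition is known \cite{Fe,Po}. We prove it because we need the relations \eqref{split}.

\begin{pro}\label{diagonal}
A centered measure is in the Meixner class if and only if $V$ is a polynomial of degree at most two. In that case $G$ is a generating function, each term of $\Phi$ has the same degree in $z$ and in $w$, and
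\begin{equation}\label{split}
\partial^w_{V(0)u}\Phi=X_u^{+,z}\Phi,\qquad \partial^z_{V(0)u}\Phi=X_u^{+,w}\Phi,\qquad X_u^{0,z}\Phi=X_u^{0,w}\Phi.
\end{equation}
\end{pro}
\begin{proof}
Let $\mu$ be in the Meixner class. Integrating the generating function against $1$ gives $\omega=-K(\psi)$. Integrating it against $x$ shows that $m(\psi(z))$ is linear. After a linear change of $z$, the generating function is therefore $G$. Integrating against $xx^\top$ shows that $V(z)+zz^\top$ has degree at most two.

Conversely, let $V$ have degree at most two, and let $\Phi_{j,k}$ be the part of $\Phi$ of degree $j$ in $z$ and $k$ in $w$. We prove by induction on $k$ that $\Phi_{j,k}=0$ for $j>k$. This holds for $k=0$ because $\Phi(z,0)=1$. The part of bidegree $(j,k)$ of Proposition \ref{basic}(2) expresses $\partial^w_{V(0)u}\Phi_{j,k+1}$ linearly through
\[
\Phi_{j+1,k},\quad\Phi_{j,k},\quad\Phi_{j-1,k},\quad\Phi_{j,k-1}.
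\]
All four vanish when $j>k+1$, and the induction is complete.

By symmetry $\Phi_{j,k}=0$ for $j\neq k$. So the homogeneous parts of $G$ are mutually orthogonal. The coefficients of those of degree less than $k$ span $\Pi_{k-1}$, and hence $\mu$ is in the Meixner class. Finally, \eqref{split} is obtained by sorting the terms of Proposition \ref{basic}(2) by the difference of their degrees in $z$ and $w$.
\end{proof}

\subsection{Separable solutions}
Let $\mu$ have exponential moments near $0$. For small $t$, let $H_{[k]}(t)$ and $h_k(t;a,b)$ refer to the measure $e^{\ip tx}\mu$. Then
\[
H_{[0]}(t)=e^{K(t)},\qquad V_t:=H_{[1]}(t)/H_{[0]}(t)=\nabla^2K(t).
\]
For a matrix $M$, define $\eta_{M,[k]}$ by $\chi_{[k]}(Mx)=\eta_{M,[k]}\chi_{[k]}(x)$.

\begin{definition}
The Toda flow of $\mu$ is \emph{separable at the site $k$} if there is a constant matrix $C_k$ such that
\begin{equation}\label{sep}
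H_{[k]}(t)=H_{[0]}(t)\,\eta_{V_t,[k]}\,C_k .
\end{equation}
\end{definition}

For $D=1$, this says that the recurrence coefficients $H_{[k]}/H_{[k-1]}$ are constant multiples of one function of $t$. By \eqref{hk}, equation \eqref{sep} is equivalent to $h_k(t;a,b)=H_{[0]}(t)\,c_k(V_ta,b)$ with $c_k$ independent of $t$.

\begin{theorem}\label{thm:toda}
For a measure with exponential moments near $0$ the following are equivalent:
\begin{enumerate}
\item it is in the Meixner class;
\item its Toda flow is separable at every site;
\item its Toda flow is separable at the site $k=2$.
\end{enumerate}
In that case $c_k(z,b)=k!\,\big((X_b^+)^k1\big)(z)$, and the tau functions $\tau_k=\prod_{j<k}\det H_{[j]}$ are
\begin{equation}\label{tau}
\tau_k(t)=\tau_k(0)\,e^{\binom{k+D-1}{D}K(t)}\Big(\frac{\det V_t}{\det V_0}\Big)^{\binom{k+D-1}{D+1}}.
\end{equation}
\end{theorem}
\begin{proof}
Assume (1) and center $\mu$. After normalizing and centering, the measure $e^{\ip tx}\mu$ has variance function $V(m(t)+z)$. Its constant term is $V_t$ and its quadratic part is again $B$. So $X_u^+$ does not depend on $t$.

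Let $G_t$ and $\Phi_t$ belong to this measure. By \eqref{split}, the series $\Psi(z,b)=\Phi_t(z,V_tb)$ satisfies $\partial_u^b\Psi=X_u^{+,z}\Psi$ and $\Psi(z,0)=1$. Hence $\Psi=\sum_k(X_b^+)^k1/k!$. On the other hand $G_t(V_ta,\cdot)=\sum_kP_k[a]/k!$, so
\[
\Psi(V_ta,b)=\sum_k\frac{h_k(t;a,b)}{k!^2\,H_{[0]}(t)}.
\]
This proves (2) and the formula for $c_k$. Taking determinants in \eqref{sep}, with $\det\eta_{M,[j]}=(\det M)^{\binom{j+D-1}{D}}$, gives \eqref{tau}.

Clearly (2) implies (3). That (3) implies (1) is shown in Appendix \ref{p:site2}.
\end{proof}

\section{Classification of the Meixner class}\label{s:meixner}

In this section $\mu$ is standardized and $V(z)=I+A_z+B(z)$. We put $A(u,v,w)=\ip{A_uv}w$. We let $T(u,z;v,w)$ be the four-linear form, symmetric within each pair, with
\[
T(z,z;v,w)=\ip{B(z)v}w .
\]

\subsection{The structure algebra}
\begin{definition}
Define the operators $u\bx v$ by $\ip{(u\bx v)z}w=T(u,z;v,w)$. The \emph{structure algebra} is the Lie algebra $\h$ of all $M\in\mathfrak{gl}(E)$ such that
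\begin{equation}\label{inv}
T(Mu,z;v,w)+T(u,Mz;v,w)=T(u,z;M^\top v,w)+T(u,z;v,M^\top w)
\end{equation}
for all $u,z,v,w$.
\end{definition}

Note that $I\in\h$.

\begin{pro}\label{structure}
\begin{enumerate}
\item $A(u,v,w)$ is totally symmetric, and
\begin{equation}\label{gauss}
\ip{[A_v,A_u]z}w=2T(z,v;u,w)-2T(z,u;v,w).
\end{equation}
\item $T(u,z;v,w)=T(v,w;u,z)$, and $\h$ is closed under transposition.
\item $A_u\in\h$ and $u\bx v\in\h$ for all $u,v$.
\end{enumerate}
\end{pro}
\begin{proof}
(1) By Proposition \ref{basic}(3), the expression $A(V(z)u,v,w)+2T(z,V(z)u;v,w)$ is symmetric in $u,v,w$. Its terms of degree $0$ and $1$ in $z$ give the two statements.

(2) Write $\varphi=\log\Phi=\varphi_1+\varphi_2+\cdots$, with $\varphi_k$ of degree $k$ in each variable. The first relation in \eqref{split} reads
\[
\partial_u^w\varphi=\ip uz+\partial^z_{B(z)u}\varphi .
\]
It gives $\varphi_1=\ip zw$ and $\varphi_2=\frac12T(z,z;w,w)$. Since $\varphi(z,w)=\varphi(w,z)$, the two pairs in $T$ can be exchanged. Exchanging them in \eqref{inv} shows that $M^\top\in\h$ whenever $M\in\h$.

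(3) Suppose that a matrix $M$ satisfies
\begin{equation}\label{kill}
\partial^z_{Mz}\Phi=\partial^w_{M^\top w}\Phi .
\end{equation}
Then $\varphi_2$ satisfies the same equation, and polarization gives \eqref{inv}. So it suffices to verify \eqref{kill}.

For $M=A_u$ it is the last relation in \eqref{split}, because $A_zu=A_uz$ and $A_u$ is symmetric. Next, operators in $z$ commute with operators in $w$, so \eqref{split} gives
\[
\partial_u^zX_v^{+,z}\Phi=\partial_v^wX_u^{+,w}\Phi,\qquad X_v^{+,z}\partial_u^z\Phi=X_u^{+,w}\partial_v^w\Phi .
\]
Subtract these, and use $[\partial_u,X_v^+]=\ip uv+2\partial_{(u\bx v)z}$. Since $(u\bx v)^\top=v\bx u$ by (2), we obtain \eqref{kill} for $M=u\bx v$.
\end{proof}

\begin{pro}\label{reducible}
If $\h$ has a proper nonzero invariant subspace, then $\mu$ is a product of two measures in the Meixner class. Otherwise the complexification $\h_\C$ acts irreducibly on $\C^D$.
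\end{pro}
\begin{proof}
Let $E'$ be invariant. Then so is $E''=(E')^\perp$. Take all arguments of $A$ and $T$ in $E'\cup E''$. By Proposition \ref{structure}(3), $A(u,v,w)$ vanishes when $v$ and $w$ lie in different summands, and $T(u,z;v,w)$ vanishes when $z$ and $w$ do. By their symmetries, both forms vanish unless all arguments lie in one summand. Hence $V(z)=V'(z')\oplus V''(z'')$. The equation for $m$ then decouples, $K=K'+K''$, and $\mu$ is a product. Its factors have variance functions $V'$ and $V''$.

Suppose now that $\h$ is irreducible and $\h_\C$ is not. Then $\h$ commutes with a non-scalar real matrix. The commutant is closed under transposition and its symmetric elements are scalar. So it contains a matrix $S$ with $S^\top=-S$ and $S^2=-I$. As $S$ commutes with every $A_u$, and $A$ is totally symmetric,
\[
A(Su,v,w)=-A(u,Sv,w)=A(u,v,Sw)=-A(Su,v,w).
\]
Thus $A=0$. By \eqref{gauss}, $T$ is then totally symmetric. Since $S$ commutes with every $u\bx v$, the same computation gives $T=0$. But then $\h=\mathfrak{gl}(E)$, which does not commute with $S$.
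\end{proof}

\subsection{The irreducible case}
The $k$-th \emph{prolongation} $\h^{(k)}$ is the space of symmetric $(k+1)$-linear maps $S:E^{k+1}\to E$ such that $S(u_1,\dots,u_k,\cdot)\in\h$ for all $u_1,\dots,u_k$.

\begin{pro}\label{dichotomy}
Let $\h_\C$ be irreducible. Then either $B(z)=\kappa zz^\top$ for some $\kappa\in\R$, or $\mu$ is an affine image of a Wishart law.
\end{pro}
\begin{proof}
We apply Theorem \ref{cartan}. Suppose first that $\h_\C$ is $\mathfrak{gl}(D)$ or $\mathfrak{csp}(D)$. Then the symmetric square of $\C^D$ is an irreducible $\h_\C$-module. By \eqref{inv}, $T$ defines an endomorphism of this module. Schur's lemma gives $T(z,z;w,w)=\kappa\ip zw^2$, which is the first alternative.

In the remaining case
\begin{equation}\label{finite}
\dim\h^{(1)}\leq D,\qquad \h^{(2)}=0,
\end{equation}
and $T\neq0$ because $\h\neq\mathfrak{gl}(E)$. We proceed in three steps.

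\emph{Step 1: completing the square.} For $v\in E$ put $B_v(u,z)=(u\bx v)z$. This is symmetric in $u,z$, so $B_v\in\h^{(1)}$ by Proposition \ref{structure}(3). By \eqref{inv}, the kernel of $v\mapsto B_v$ is $\h$-invariant. It is not $E$, so it is $0$. By \eqref{finite}, $v\mapsto B_v$ is a bijection from $E$ onto $\h^{(1)}$.

The map $(u,v)\mapsto A_uv$ also belongs to $\h^{(1)}$. It therefore equals $2B_e$ for some $e\in E$. Using the symmetries of $A$ and $T$ we get
\begin{equation}\label{Ae}
A(u,v,w)=2T(u,v;e,w)=2T(e,u;v,w).
\end{equation}
Hence, with $y=z+e$ and $C=I-B(e)$,
\[
V=C+B(y).
\]

\emph{Step 2: $C=0$.} Proposition \ref{basic}(3) now says that
\begin{equation}\label{codazzi}
T\big(y,\,Cu+B(y)u;\,v,w\big)\quad\text{is symmetric in }u,v,w.
\end{equation}
The part linear in $y$ is $T(y,Cu;v,w)=\ip{B_{Cu}(v,w)}y$. So the map $(u,v,w)\mapsto B_{Cu}(v,w)$ is totally symmetric and belongs to $\h^{(2)}$. By \eqref{finite} it vanishes. As $v\mapsto B_v$ is injective, $C=0$.

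\emph{Step 3: the Jordan algebra.} Define a commutative product by $uv=J_uv=\frac12A_uv$. The operators $J_u$ are symmetric. By \eqref{Ae} we have $\ip{uz}w=T(u,z;e,w)$ and $J_e=B(e)=I$, so $e$ is a unit. Take $M=J_a$ and $v=e$ in \eqref{inv}. This gives
\[
T(u,z;a,w)=\ip{(au)z+u(az)-a(uz)}{w},\qquad\text{and so}\qquad B(y)=2J_y^2-J_{y^2}.
\]
By \eqref{codazzi}, $T(y,B(y)u;e,w)=T(y,y^2;u,w)$. Written out, this is
\[
2J_y^3+J_{y^3}=J_{y^2}J_y+2J_yJ_{y^2}.
\]
The left side is symmetric, so the skew part of the right side vanishes: $[J_y,J_{y^2}]=0$. This is the Jordan identity.

Thus $E$ is a Euclidean Jordan algebra and $V=B(y)$ is its quadratic representation. The function $y(\theta)=m(\theta)+e$ solves $\dd y=B(y)\dd\theta$ with $y(0)=e$. By \eqref{inverse}, $y(\theta)=(e-\theta)^{-1}$. Lemma \ref{wishart} completes the proof.
\end{proof}

\subsection{The list}
\begin{theorem}\label{thm:meixner}
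A measure is in the Meixner class if and only if it is an affine image of a finite product of laws with Laplace transforms $F(t+\theta)/F(t)$. Here $t$ is an interior point of the natural domain of $F$, and $F$ is one of the following functions:
\[
\begin{array}{lll}
\text{normal, Poisson} & e^{\theta^2/2},\quad \exp(e^\theta) & \theta\in\R,\\[3pt]
\text{multinomial} & \big(1+\sum_{i\leq n}e^{\theta_i}\big)^N & N\in\{1,2,\dots\},\\[3pt]
\text{negative multinomial} & \big(1-\sum_{i\leq n}e^{\theta_i}\big)^{-p} & p>0,\\[3pt]
\text{hyperbolic} & \big(\cos\theta_n-\sum_{i<n}e^{\theta_i}\big)^{-p} & p>0,\\[3pt]
\text{gamma type} & \big(-\theta_{j+1}-\sum_{i\leq j}e^{\theta_i}-\frac12\sum_{j+1<i\leq n}\theta_i^2\big)^{-p} & p>0,\ 0\leq j<n,\\[3pt]
\text{Wishart} & \det(-\theta)^{-p} & p\text{ as in \eqref{wallach}}.
\end{array}
\]
In the four middle rows $\theta\in\R^n$ with $n\geq1$. In the last row $\theta$ belongs to a simple Euclidean Jordan algebra of rank at least two.

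Equivalently, every natural exponential family on $\R^D$ with a quadratic variance function is, up to an affine map, a product of simple quadratic families and Wishart families.
\end{theorem}
\begin{proof}
By Proposition \ref{reducible} and induction on $D$, a measure in the Meixner class is an affine image of a product of measures to which Proposition \ref{dichotomy} applies. Factors of the first kind are simple quadratic, and Theorem \ref{casalis} lists them. Factors of the second kind are products of Wishart laws on simple algebras, and those of rank one are gamma laws.

Conversely, each law in the list has a quadratic variance function, and this property passes to products and affine images. The last statement follows by applying the first to any member of the family.
\end{proof}

With Theorem \ref{thm:toda}, this lists all separable solutions of \eqref{toda} that come from a measure. For example, when $B(z)=\kappa zz^\top$ we find
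\[
h_k(t;a,b)=k!\prod_{j<k}(1+j\kappa)\;e^{K(t)}\ip{V_ta}b^k.
\]

\section{Classification of the Bochner class}\label{s:bochner}

\subsection{The Pearson equation}
\begin{definition}
The measure $\mu$ is in the \emph{Bochner class} if there are an operator
\[
L=\sum_{a,b}g_{ab}(x)\partial_a\partial_b+\sum_ab_a(x)\partial_a
\]
with polynomial coefficients, and numbers $\lambda_k$ with $\lambda_1\neq0$, such that $LP=\lambda_kP$ for every orthogonal polynomial $P$ of degree $k$ and every $k$.
\end{definition}

\begin{definition}
A \emph{Pearson kernel of type $\kappa$} is a symmetric matrix $g(x)$ such that $g(x)+\kappa xx^\top$ is affine in $x$ and
\begin{equation}\label{pearson}
\int(x-\bar x)f\dd\mu=\int g\,\nabla f\dd\mu
\end{equation}
for all polynomials $f$. Here $\bar x$ is the mean of $\mu$.
\end{definition}

\begin{pro}\label{kernel}
A measure is in the Bochner class if and only if it has a Pearson kernel of some type $\kappa$. One may then take
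\[
L=\tr(g\nabla^2)-\ip{x-\bar x}{\nabla},\qquad \lambda_k=-k\big(1+(k-1)\kappa\big).
\]
\end{pro}
\begin{proof}
See Appendix \ref{p:kernel}.
\end{proof}

\begin{pro}\label{normal}
A Pearson kernel of a standardized measure has the form
\[
g(x)=(1+\kappa)I+J_x-\kappa xx^\top,
\]
where $\ip{J_uv}w$ is a totally symmetric trilinear form. Moreover $\kappa\geq0$.
\end{pro}
\begin{proof}
See Appendix \ref{p:normal}.
\end{proof}

We write $uv=J_uv$, $u^1=u$ and $u^{j+1}=uu^j$. This product is commutative, and the scalar product is \emph{associative}: $\ip{uv}w=\ip u{vw}$.

\subsection{The case $\kappa=0$}
\begin{pro}\label{jordan}
Let $\mu$ be standardized, with Pearson kernel $I+J_x$. Then $uv$ is a Jordan product and
\begin{equation}\label{geometric}
m(\theta)=\sum_{j\geq1}\theta^j .
\end{equation}
Moreover, $\mu$ is an affine image of the product of a Gaussian and a Wishart law. The Gaussian factor is absent when the algebra has a unit.
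\end{pro}
\begin{proof}
Apply \eqref{pearson} to $e^{\ip\theta x}$, degree by degree. This gives $m=\theta+\theta m$, and hence \eqref{geometric}.

Since $m=\nabla K$, the part of $K$ of degree five is $\frac15\ip{\theta^4}\theta=\frac15\ip{\theta\theta^2}{\theta^2}$, and its gradient must be $\theta^4$. By associativity of the form, this gradient is $\frac15(\theta^2\theta^2+4\theta^4)$. Therefore $\theta^2\theta^2=\theta^4$. Differentiating this identity we obtain
\begin{equation}\label{linearized}
4J_{\theta^2}J_\theta=J_{\theta^3}+J_\theta J_{\theta^2}+2J_\theta^3 .
\end{equation}
The skew part of \eqref{linearized} is $5[J_{\theta^2},J_\theta]=0$, which is the Jordan identity.

The subspace $E_0=\{u:J_u=0\}$ is an ideal, and so is $E_1=E_0^\perp$. If $u\in E_1$ and $u^2=0$, then \eqref{linearized} gives $J_u^3=0$. As $J_u$ is symmetric, $J_u=0$, and so $u=0$. Thus $E_1$ has no nonzero nilpotent elements. It therefore has a unit and is a Euclidean Jordan algebra (Appendix \ref{a:jordan}).

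By \eqref{geometric}, $K$ is the sum of $\frac12|\theta_0|^2$, with $\theta_0\in E_0$, and a convergent series on $E_1$. Lemma \ref{wishart} identifies the second factor. If $E$ has a unit, then $E_0=0$.
\end{proof}

\subsection{The case $\kappa>0$}
We reduce it to the previous case by adding one variable. Put $p=1/\kappa$ and $(p)_n=p(p+1)\cdots(p+n-1)$.

\begin{pro}\label{lift}
Let $X$ have a standardized law with a Pearson kernel of type $\kappa>0$. Let $R$ be an independent gamma variable with $\Ex R^n=(p)_n$, and put $Y=RX$. Then the law of $(R,Y)$ has the following Pearson kernel of type $0$:
\[
\tilde g(r,y)=\begin{pmatrix}r&y^\top\\ y&(p+1)rI+pJ_y\end{pmatrix}.
\]
Consequently the law of $X$ is an affine image of a Dirichlet law.
\end{pro}
\begin{proof}
The mean of $(R,Y)$ is $(p,0)$, and its covariance $\operatorname{diag}(p,\,p(p+1)I)$ is invertible. For $f$ homogeneous of degree $j$, Euler's identity turns \eqref{pearson} into
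\[
(p+j)\,\Ex[Xf(X)]=\Ex\big[((p+1)I+pJ_X)\nabla f(X)\big].
\]
Take $F(r,y)=r^if(y)$ and $n=i+j$. Then
\begin{align*}
\Ex[(R-p)F]&=n\,(p)_n\Ex f(X)=\Ex\big[R\,\partial_rF+\ip Y{\nabla_yF}\big],\\
\Ex[YF]&=(p)_n(i+p+j)\,\Ex[Xf(X)]=\Ex\big[Y\partial_rF+((p+1)RI+pJ_Y)\nabla_yF\big].
\end{align*}
This is \eqref{pearson} for $\tilde g$.

Now write $(R,Y)=Q(X'+c)$, with $Q$ linear and $X'$ standardized. The kernel of $X'$ is $I+J'_{x'}=Q^{-1}\tilde gQ^{-\top}$. Let $e$ be the vector with $R=\ip e{X'+c}$. The first column of $\tilde g(r,y)$ is $(r,y)$, so
\[
(I+J'_{x'})e=x'+c\qquad\text{for all }x'.
\]
Hence $c=e$, and $e$ is a unit for the product $J'$. By Proposition \ref{jordan} and Lemma \ref{wishart}, $X'+e$ is a linear image of a Wishart variable $W$, and $R=\ip e{X'+e}=\tr W$. So $(1,X)=(R,Y)/R$ is a linear image of $W/\tr W$.
\end{proof}

\subsection{The list}
\begin{theorem}\label{thm:bochner}
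A measure on $\R^D$ is in the Bochner class if and only if it is an affine image of one of the following:
\begin{enumerate}
\item the product of a Gaussian law on $\R^j$ and a Wishart law on a Euclidean Jordan algebra of dimension $D-j$, where $0\leq j\leq D$;
\item a Dirichlet law of a Euclidean Jordan algebra of dimension $D+1$.
\end{enumerate}
In the first case one may take $\lambda_k=-k$. In the second case put $p=\sum_ir_ip_i$ and $\bar w=\sum_ip_ie_i$. With the trace form as scalar product, one may take
\begin{equation}\label{operator}
L=\tr\big((J_w-ww^\top)\nabla^2\big)+\ip{\bar w-pw}{\nabla},\qquad \lambda_k=-k(k+p-1).
\end{equation}
\end{theorem}
\begin{proof}
Necessity follows from Propositions \ref{kernel}--\ref{lift}.

For the converse, the Gaussian law has a constant Pearson kernel. For the Wishart law, $\nabla K=\sum_ip_i(e_i-\theta_i)^{-1}$ satisfies $\nabla K-\bar w=\theta\,\nabla K$. Hence
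\begin{equation}\label{wpearson}
\Ex[(W-\bar w)F(W)]=\Ex[J_W\nabla F(W)]
\end{equation}
for all polynomials $F$. A product of such laws has a block diagonal affine kernel, which settles (1).

For (2), the variable $\tr W$ has a gamma law of parameter $p$ and is independent of $Z=W/\tr W$ (Appendix \ref{a:jordan}). If $F$ is homogeneous of degree $k$, then \eqref{wpearson} becomes
\[
(p+k)\,\Ex[ZF(Z)]-\bar w\,\Ex F(Z)=\Ex[J_Z\nabla F(Z)].
\]
By Euler's identity,
\begin{equation}\label{dpearson}
\Ex[(pZ-\bar w)F(Z)]=\Ex[(J_Z-ZZ^\top)\nabla F(Z)].
\end{equation}
On the hyperplane $\tr w=1$, the matrix $J_w-ww^\top$ annihilates the normal vector $e$. So $p^{-1}(J_w-ww^\top)$ is a Pearson kernel of type $1/p$ on this hyperplane. Proposition \ref{kernel} gives \eqref{operator} after multiplication by $p$.
\end{proof}

For $D=2$ we recover the five positive families of \cite{KS}. The next dimension reads as follows.

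\begin{cor}
For $D=3$ there are exactly eight families in the Bochner class. Four are products of Hermite and Laguerre weights, and one is the Wishart law on the circular cone. The other three are the Dirichlet laws on the tetrahedron, the ball and the bounded circular cone.
\end{cor}
\begin{proof}
The simple Euclidean Jordan algebras of dimension at most four are $\R$ and the spin factors $\mathcal S_3$ and $\mathcal S_4$. Case (1) of the theorem uses $0,\R,\R^2,\R^3$ and $\mathcal S_3$. Case (2) uses $\R^4$, $\mathcal S_4$ and $\R\oplus\mathcal S_3$.
\end{proof}

Simple algebras of rank three first appear for $D=5$, with the positive semidefinite $3\times3$ matrices of trace one. For a simple algebra of rank at least two, the smallest value in \eqref{wallach} gives the invariant measure on a sphere or a projective space.

\subsection{Quasi-definite functionals}
Krall and Sheffer also allowed real or complex linear functionals whose truncated moment matrices are invertible, and they required distinct eigenvalues. Such functionals are called quasi-definite. We normalize them to have total mass one.

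Let $\J$ be a Jordan algebra with a nondegenerate associative symmetric form. The operators $J_{\theta^i}$ are symmetric and commute, so $\nabla\ip{\theta^j}\theta=(j+1)\theta^j$. Hence \eqref{geometric} is a gradient, and it defines a centered functional on $\J$ with Pearson kernel $I+J_x$. We call it $\mathcal W_\J$.

Suppose that $\J$ has a unit $e$ and that $p=\ip ee$ is not one of $0,-1,-2,\dots$. Put $y=x+e$, and for $F(y)$ homogeneous of degree $k$ set
\[
\mathcal D_\J(F)=\mathcal W_\J(F)/(p)_k .
\]
The Pearson equation gives $\mathcal W_\J(\ip eyF)=(p+k)\mathcal W_\J(F)$. So $\mathcal D_\J$ is a functional on the hyperplane $\ip ey=1$.

\begin{theorem}\label{thm:formal}
A quasi-definite functional in $D$ variables solves the Krall--Sheffer problem, with distinct eigenvalues, if and only if it is an affine image of some $\mathcal W_\J$ with $\dim\J=D$, or of some $\mathcal D_\J$ with $\dim\J=D+1$.
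\end{theorem}
\begin{proof}
Center the functional and replace the scalar product by the bilinear form defined by its covariance. The following parts of the arguments above use no positivity: Proposition \ref{kernel}, the form of $g$ in Proposition \ref{normal}, and the proofs of \eqref{geometric} and of the Jordan identity. This settles the case $\kappa=0$.

Let $\kappa\neq0$ and $p=1/\kappa$. The eigenvalues are distinct exactly when no $(p)_n$ vanishes. Define the lifted functional by $r^if(y)\mapsto(p)_{i+j}\int f$, for $f$ homogeneous of degree $j$. The proof of Proposition \ref{lift} shows that it is a linear image of $\mathcal W_\J$, in the variable $x'+e$, for an algebra with unit $e$. Here $r=\ip e{x'+e}$ has mean $p=\ip ee$. So the given functional is an affine image of $\mathcal D_\J$.

Conversely, the computation leading to \eqref{dpearson}, with $\bar w=e$, gives a Pearson kernel of type $1/p$ for $\mathcal D_\J$.
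\end{proof}

\appendix

\section{Euclidean Jordan algebras}\label{a:jordan}
A Jordan algebra is a commutative algebra whose multiplication operators satisfy $[J_x,J_{x^2}]=0$. A finite-dimensional real Jordan algebra without nonzero nilpotent elements has a unit \cite[Ch.~IV]{Sc}. A unital real Jordan algebra with an associative scalar product is called \emph{Euclidean}. We use the following facts from \cite{FK}.

A Euclidean Jordan algebra is an orthogonal sum of simple ideals. On each of them the scalar product is a positive multiple of $\tr(xy)$. The simple algebras are:
\begin{itemize}
\item $\R$, of rank $1$;
\item the spin factors $\mathcal S_n$ of dimension $n\geq3$, with $r=2$ and $a=n-2$;
\item the Hermitian $r\times r$ matrices over $\R$, $\C$ or $\mathbb H$, with $r\geq3$ and $a=1,2,4$;
\item the Hermitian $3\times3$ octonionic matrices, with $a=8$.
\end{itemize}
Inversion satisfies
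\begin{equation}\label{inverse}
\dd(x^{-1})=-(2J_y^2-J_{y^2})\dd x,\qquad y=x^{-1}.
\end{equation}

By Gindikin's theorem (\cite{Gi}, \cite[Ch.~VII]{FK}), for $p>0$ the function $\det(e-\theta)^{-p}$ on a simple algebra is the Laplace transform of a positive measure exactly when $p$ satisfies \eqref{wallach}. This measure is $e^{-\tr w}$ times a measure homogeneous of degree $rp$. It follows that, for a Wishart variable on any Euclidean Jordan algebra, $\tr W$ is a gamma variable of parameter $\sum r_ip_i$, independent of $W/\tr W$.

\begin{lemma}\label{wishart}
Let $X$ take values in a Euclidean Jordan algebra with scalar product $\sum_ip_i\tr(x_iy_i)$, and suppose that $m(\theta)=\sum_{j\geq1}\theta^j$. Then $W=\sum_ip_i(X_i+e_i)$ has a Wishart law, and $\tr W=\ip e{X+e}$.
\end{lemma}
\begin{proof}
We have
\[
K(\theta)=\sum_{j\geq1}\frac{\ip{\theta^j}\theta}{j+1}=-\sum_ip_i\big(\log\det(e_i-\theta_i)+\tr\theta_i\big).
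\]
This converges near $0$, so $\Ex\,e^{\tr(\theta W)}=\prod_i\det(e_i-\theta_i)^{-p_i}$. Gindikin's theorem gives \eqref{wallach}.
\end{proof}

\section{Prolongations and simple quadratic families}\label{a:cited}

\begin{theorem}[Cartan, Kobayashi--Nagano; \cite{Car,KN,GQS}]\label{cartan}
Let $\mathfrak g\subset\mathfrak{gl}(D,\C)$ be a Lie algebra that acts irreducibly and contains the identity. Then one of the following holds:
\begin{enumerate}
\item $\mathfrak g=\mathfrak{gl}(D,\C)$;
\item $\mathfrak g=\mathfrak{csp}(D,\C)=\C I\oplus\mathfrak{sp}(D,\C)$ for some symplectic form on $\C^D$;
\item $\mathfrak g^{(2)}=0$ and $\dim\mathfrak g^{(1)}\in\{0,D\}$.
\end{enumerate}
\end{theorem}

Prolongations are defined by linear equations, so they commute with complexification.

\begin{theorem}[Casalis \cite{Ca2}]\label{casalis}
Up to affine maps, the natural exponential families on $\R^n$ whose variance function is $\kappa mm^\top$ plus an affine function of $m$ are the products of normal and Poisson families, and the multinomial, negative multinomial, hyperbolic and gamma type families listed in Theorem \ref{thm:meixner}.
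\end{theorem}

\section{Proofs}\label{a:proofs}

\subsection{End of the proof of Theorem \ref{thm:toda}}\label{p:site2}
Center $\mu$. All derivatives of $K$ below are taken at $t$, and $K'''(a,a)$ denotes the vector $\partial_a^2\nabla K$. With $y=x-m(t)$,
\[
P_2[a]=\ip ay^2-\ip{V_ta}a-\ip{V_t^{-1}K'''(a,a)}y .
\]
Hence
\[
\frac{h_2(t;a,b)}{H_{[0]}(t)}=2\ip{V_ta}b^2+K''''(a,a,b,b)-\ip{V_t^{-1}K'''(a,a)}{K'''(b,b)}.
\]
Put $f(m)=\ip{V(m)b}b$, so that $f(m(t))=K''(b,b)$. By the chain rule, the last two terms add up to $f''(m(t))(V_ta,V_ta)$. With $z=V_ta$ we obtain
\[
\frac{h_2(t;a,b)}{H_{[0]}(t)}=2\ip zb^2+f''(m(t))(z,z).
\]
Separability at $k=2$ says that the right side, as a function of $z$ and $b$, does not depend on $t$. So $V$ has constant second derivatives, and Proposition \ref{diagonal} applies. \qed

\subsection{Proof of Proposition \ref{kernel}}\label{p:kernel}
Let $\mu$ be centered and in the Bochner class. We may assume that $g$ is symmetric and $\lambda_1=-1$. Every polynomial is a sum of orthogonal polynomials. So $L$ is symmetric, $\int Lf\dd\mu=0$, and $Lx_a=-x_a$. Integrating
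\[
L(x_af)=-x_af+x_aLf+2(g\nabla f)_a
\]
gives \eqref{pearson}.

The monomial $x_ax_b$ is an orthogonal polynomial of degree two plus an affine function. Therefore $2g_{ab}=L(x_ax_b)+2x_ax_b$ agrees almost everywhere with $(2+\lambda_2)x_ax_b$ plus an affine function. This is a Pearson kernel of type $\kappa=-1-\lambda_2/2$.

Conversely, let $g$ be a Pearson kernel and let $L$ and $\lambda_k$ be as stated. Apply the $a$-th component of \eqref{pearson} to $f\,\partial_ah$ and sum over $a$. This gives
\begin{equation}\label{green}
\int f\,Lh\dd\mu=-\int\ip{g\nabla f}{\nabla h}\dd\mu ,
\end{equation}
so $L$ is symmetric. Also $L-\lambda_k$ maps $\Pi_k$ into $\Pi_{k-1}$. If $P$ is an orthogonal polynomial of degree $k$ and $Q=(L-\lambda_k)P$, then for every $f\in\Pi_{k-1}$
\[
\int Qf\dd\mu=\int P\,(L-\lambda_k)f\dd\mu=0 .
\]
Taking $f=Q$ shows that $Q=0$ almost everywhere. For a quasi-definite functional, $Q=0$ because the pairing on $\Pi_{k-1}$ is nondegenerate. \qed

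\subsection{Proof of Proposition \ref{normal}}\label{p:normal}
Taking $f$ linear in \eqref{pearson} gives $\int g\dd\mu=I$. This fixes the constant term of $g$. Write $(J_x)_{ab}=\sum_cJ_{ab,c}x_c$ and take $f=x_bx_c$. Then
\[
(1+2\kappa)\int x_ax_bx_c\dd\mu=J_{ab,c}+J_{ac,b}.
\]
The left side and $J_{ab,c}$ are symmetric in $a,b$. Hence $J_{ac,b}=J_{bc,a}$, and $J$ is totally symmetric.

Let $u$ maximize $\ip{u^2}u$ on the unit sphere. Then $u^2=\gamma u$ for some $\gamma\in\R$. The law $\nu$ of $y=\ip ux$ satisfies
\[
\int yf\dd\nu=\int\sigma f'\dd\nu,\qquad \sigma(y)=1+\kappa+\gamma y-\kappa y^2 .
\]
The support of $\nu$ is infinite. Otherwise we could choose $f$ with $f=y$ and $f'=0$ on the support, and obtain $1=0$. For any polynomial $q$, the choice $f(y)=\int_0^yq^2$ has $yf\geq0$, so $\int\sigma q^2\dd\nu\geq0$.

Let $\pi_k$ be the orthonormal polynomials of $\nu$. Proposition \ref{kernel} and \eqref{green}, applied to $\nu$, give
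\[
k\big(1+(k-1)\kappa\big)=\int\sigma\,(\pi_k')^2\dd\nu\geq0
\]
for all $k$. Hence $\kappa\geq0$. \qed

\end{document}
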